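# The upper-tail large deviation principle for the KPZ equation: general initial data, limit shapes and symmetry breaking

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a full upper-tail large deviation principle (LDP) for the KPZ equation, jointly in all starting and ending points. It holds at short, unit and long times, from the deep tail of the weak-noise regime to the hyperbolic regime. We deduce space-time LDPs and limit shapes for general deterministic and Brownian initial data. This proves two conjectures of Lin and Tsai, a conjecture of Gaudreau Lamarre, Lin and Tsai, and the deep-tail symmetry breaking predicted by Janas, Kamenev and Meerson.

## 1. Introduction

Let $Z(s,x;t,y)$ be the Green's function of $\partial_tZ=\frac12\partial_y^2Z+\xi Z$, where $\xi$ is space-time white noise. Logarithms of solutions solve the KPZ equation. Throughout, $N=N_n$ and $T=T_n$ are arbitrary positive sequences with
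$$N\ge1,\qquad A:=N^2T\to\infty. \tag{1}$$
We measure time in units of $T$, space in units of $NT$, and height in units of $A$. Put
$$S:=N^3T=NA,\qquad \kappa:=\tfrac{4\sqrt2}{3}.$$

### Previous results

Gaudreau Lamarre, Lin and Tsai [GLLT] considered noise $\sqrt\varepsilon\,\xi$ and narrow-wedge data, conditioned to exceed height $\lambda$ at one point. Sending $\varepsilon\to0$ and then $\lambda\to\infty$, they obtained the rate $\frac43\lambda^{3/2}$ and the limit shape. They conjectured the same rate for symmetric decreasing data. They noted that new ideas are needed for Brownian data, where symmetry breaking is predicted [JKM]. Tsai [Ts] later proved narrow-wedge formulas at finite $\lambda$, under a spectral assumption when $\lambda$ is large.

The strongest space-time result is due to Lin and Tsai [LT]. They assume (1) and $N\to\infty$. They treat narrow-wedge data, conditioned at finitely many points at one time, in a strictly concave configuration. In [LT, §1.6] they conjecture that:

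* their theorem holds without concavity and for all $N\ge1$;
* for two-delta data the symmetry breaks, with two limit shapes of probability $\frac12$ each.

For times bounded below, upper tails at a fixed time and terminal profiles are studied in [DT1, GL, GH]. Full upper-tail LDPs are known for TASEP [QT] and for the directed landscape [DDV]. The narrow-wedge marginals of the latter are solved in [DT2]. These results do not imply an LDP for the KPZ equation, which is not even close to the directed landscape when $T$ is bounded.

### New results

Let $U=\{u=(s,x;t,y):s<t\}$, and give $C(U)$ the topology of locally uniform convergence. Write
$$|u|=t-s,\qquad d(u)=-\frac{(y-x)^2}{2|u|}.$$
Our main object is
$$L_n(u)=\frac1A\Big[\log\Big(\sqrt{2\pi T|u|}\;Z(Ts,NTx;Tt,NTy)\Big)+\frac{T|u|}{24}\Big].$$
The centering $T|u|/24$ is necessary when $N$ is bounded and negligible when $N\to\infty$.

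We use the rate function of [DDV], rescaled. Take countably many $H^1$ paths $\gamma_i:[s_i,t_i]\to\mathbb R$ and densities $\rho_i\ge0$ with $\sum_i\int\rho_i^{3/2}<\infty$. Assume the sets $\{(r,\gamma_i(r)):\rho_i(r)>0\}$ are disjoint. The sum $\mu$ of the images of $\rho_i(r)\,dr$ under $r\mapsto(r,\gamma_i(r))$ is called a *network measure*. Define
$$e_\mu(u)=\sup_\gamma\Big\{\mu(\operatorname{graph}\gamma)-\tfrac12\int_s^t\dot\gamma^2\Big\},\qquad I(e_\mu)=\kappa\sum_i\int\rho_i^{3/2},$$
where $\gamma$ ranges over $H^1$ paths from $(s,x)$ to $(t,y)$. Set $I=\infty$ on the rest of $C(U)$.

**Theorem 1.** *Under (1), $L_n$ satisfies the LDP in $C(U)$ with speed $S$ and good rate function $I$.*

Now take nonzero positive initial measures $Z_n^0$ that integrate every Gaussian, and put
$$h_n(t,y)=\frac1A\Big[\log\int Z(0,x;Tt,NTy)\,Z_n^0(dx)+\frac{Tt}{24}\Big].$$
With $m_n(B)=T^{-1/2}Z_n^0(NT\cdot B)$, this reads
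$$h_n(t,y)=\frac1A\log\Big[(2\pi t)^{-1/2}\int e^{AL_n(0,x;t,y)}\,m_n(dx)\Big]. \tag{2}$$
We consider two classes of data.

* **Deterministic data with profile $f$.** Here $f:\mathbb R\to[-\infty,\infty)$ is upper semicontinuous, $f\not\equiv-\infty$, and $f\le C(1+|x|)$. We require
$$A^{-1}\log\int e^{Ag}\,dm_n\to\sup(f+g)$$
for every continuous $g$ with $\limsup_{|x|\to\infty}g(x)/x^2<0$. Examples are $Z_n^0=e^{Af(x/NT)}dx$ with $f$ continuous, and finite sums $Z_n^0=\sqrt T\sum_i e^{Af(x_i)}\delta_{NTx_i}$. The narrow wedge is $\sqrt T\delta_0$.
* **Brownian data.** Here $Z_n^0=e^{\sigma B(x)}dx$, where $\sigma>0$ and $B$ is a two-sided Brownian motion independent of $\xi$.

Write $(f\star e)(t,y)=\sup_x\{f(x)+e(0,x;t,y)\}$.

**Theorem 2.** *For every compact $Q\subset(0,\infty)\times\mathbb R$, $h_n$ satisfies the LDP in $C(Q)$ with speed $S$. For deterministic and Brownian data respectively, the good rate function is*
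$$\inf\{I(e):f\star e=h\text{ on }Q\},\qquad \inf\Big\{I(e)+\frac1{2\sigma^2}\int f'^2:\ f(0)=0,\ f\star e=h\text{ on }Q\Big\}.$$

Say that $h_n$ *concentrates on a set $\mathcal H$ given $E_n$* if, for every compact $Q\subset(0,1]\times\mathbb R$ and every $\zeta>0$,
$$\limsup_n\frac1S\log P\Big(\inf_{H\in\mathcal H}\sup_Q|h_n-H|\ge\zeta\ \Big|\ E_n\Big)<0.$$
For events that also depend on a window size $\delta$, we take $\limsup$ or $\liminf$ in $n$ first and then let $\delta\to0$.

Suppose $\mathcal H=\{H_+,H_-\}$ consists of two distinct mirror images. We call them *equally likely* if $P(\sup_Q|h_n-H_\pm|\le\zeta\mid E_n)\to\frac12$ whenever $Q$ is symmetric and $2\zeta<\sup_Q|H_+-H_-|$.

**Theorem 3 (narrow wedge, general terminal conditioning).** *Let $\Lambda$ be a finite union of compact intervals, which may be points. Let $\psi\in C(\Lambda)$ satisfy $\psi\ge-x^2/2$, and suppose that*
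$$\mathcal E=\inf\Big\{\tfrac12\int(\phi'^2-x^2)\,dx:\ \phi|_\Lambda=\psi,\ \ 0\le\phi+\tfrac{x^2}2\in H^1\text{ with compact support}\Big\}$$
*is finite. Let $\phi_*$ be the minimizer and $E_n=\{\sup_\Lambda|h_n(1,\cdot)-\psi|\le\delta\}$. Then $S^{-1}\log P(E_n)\to-\mathcal E$. Given $E_n$, $h_n$ concentrates on the single function*
$$H(t,y)=\inf_x\Big\{\phi_*(x)+\frac{(x-y)^2}{2(1-t)}\Big\},\qquad H(1,\cdot)=\phi_*.$$

For finite $\Lambda$, this is the first conjecture of [LT].

In the next two theorems, $E_n$ is either $\{h_n(1,0)\ge\alpha_n\}$ with $\alpha_n\to\alpha$, or $\{|h_n(1,0)-\alpha|\le\delta\}$.

**Theorem 4 (deterministic data).** *Let $h^0=f\star d$, let $\alpha>\alpha_0:=h^0(1,0)$, and put $v=\sqrt{2(\alpha-\alpha_0)}$. Let $\mathcal Z$ be the set of maximizers of $f(z)-z^2/2$. Then*
$$S^{-1}\log P(E_n)\to-\kappa(\alpha-\alpha_0)^{3/2}.$$
*Given $E_n$, $h_n$ concentrates on $\{H_z:z\in\mathcal Z\}$, where*
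$$H_z(t,y)=\max\Big\{h^0(t,y),\ f(z)+\frac{\big(vt-|y-(1-t)z|\big)_+^2-(y-z)^2}{2t}\Big\}. \tag{3}$$
*If the data are even and $\mathcal Z=\{z,-z\}$ with $z\ne0$, then $H_z$ and $H_{-z}$ are distinct and equally likely.*

For $Z_n^0=\sqrt T(\delta_{-NT}+\delta_{NT})$, this is the second conjecture of [LT].

**Theorem 5 (Brownian data).** *Let $\alpha>0$, $v=\sqrt{2\alpha/(1+3\sigma^4)}$ and $z=\sigma^2v$. Let $H_+$ be given by (3) with $f(x)=2z\min(x_+,z)$, and put $H_-(t,y)=H_+(t,-y)$. Then*
$$S^{-1}\log P(E_n)\to-\frac{\kappa\,\alpha^{3/2}}{\sqrt{1+3\sigma^4}}.$$
*Given $E_n$, $h_n$ concentrates on $\{H_+,H_-\}$. These two shapes are distinct and equally likely.*

For $\sigma=1$, $H_+$ is the travelling ramp $\min\{\alpha,2v(y+vt)_+\}$. The factor $(1+3\sigma^4)^{-1/2}$ is known for the KPZ fixed point [FV]. The one-point rates in Theorems 4 and 5 overlap with [GL, GH] when $T$ is bounded below. Their new content is the space-time shapes and the short-time regime.

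**Relation to [GLLT].** Let $h^\varepsilon$ solve the KPZ equation with noise $\sqrt\varepsilon\,\xi$, where $\varepsilon\le1$. Take $T=2\varepsilon^2$ and $N=\sqrt\lambda/\varepsilon$, so that $S=2\lambda^{3/2}/\varepsilon$. For corresponding initial data, scaling gives, in law,
$$h_n(t,y)=(2\lambda)^{-1}h^\varepsilon(2t,2\sqrt\lambda\,y)+O(1/\lambda).$$
Our theorems hold along every sequence. They therefore hold as $\lambda\to\infty$ uniformly in $\varepsilon\in(0,1]$, and in particular in the iterated limit.

Theorem 4 with $\alpha=\frac12$ and the narrow wedge gives both main theorems of [GLLT]. For flat data it gives the same rate and their predicted shape $(t/2-|y|)_+$.

If $h_{\rm ic}$ is bounded above, and bounded below near $0$, then $e^{h_{\rm ic}}$ lies between $c\mathbf 1_{[-a,a]}$ and a constant. These two data have the wedge and flat profiles, so by monotonicity the rate is again $\frac43\lambda^{3/2}$. This proves the conjecture of [GLLT] without any symmetry assumption.

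We do not treat $N\to0$, and we do not locate the finite value of $\lambda$ at which the symmetry breaks.

**Method.** The outline follows [DDV]. One-point costs are added along disjoint geodesics, and strict monotonicity of $I$ gives the lower bound. The new task is to prove regularity and spatial decoupling at speed $S$, uniformly in $T$. Both follow from hypercontractivity with exponent $p$ proportional to $N$, since then $p^2T\asymp A$ and $p^3T\asymp S$.

## 2. Results quoted from the literature

Let $q_t$ be the heat kernel, with $q_t=0$ for $t\le0$. Put $W^\circ(u)=Z(u)/q_{|u|}(y-x)$.

**(Z)** [AJRS, §2] The field $W^\circ$ is continuous and positive. The kernel $Z$ satisfies the mild equation, has the usual chaos expansion, and satisfies the Chapman–Kolmogorov identity at all points simultaneously. The law of $W^\circ$ is invariant under translations, shears $(r,z)\mapsto(r,z+\nu r)$, spatial reflection and time reversal. Its values on non-overlapping time intervals are independent.

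Define
$$W(u)=W^\circ(Ts,NTx;Tt,NTy),\qquad X(u)=L_n(u)-d(u)=\frac{\log W(u)+T|u|/24}{A}.$$

**(T1)** There are $c,b_0>0$ such that, for all $\tau>0$ and $b\ge b_0$,
$$P\big(\log W^\circ(0,0;\tau,0)+\tau/24\le-b(\tau^{1/4}+\tau^{1/3})\big)\le e^{-cb^2}.$$
This combines [DG, Theorem 1.7] for small $\tau$ with [CG, Theorem 1.1] for $\tau$ bounded below.

**(T2)** Let $a>0$. By [DT1], as $\tau\to\infty$,
$$\tau^{-1}\log P\big(\log Z(0,0;\tau,0)+\tau/24\ge a\tau\big)\to-\kappa a^{3/2}.$$
If (1) holds and $N\to\infty$, the one-point case of [LT, Theorem 1.1] gives, as $n\to\infty$ and then $\delta\to0$,
$$S^{-1}\log P\big(|X(0,0;1,0)-a|\le\delta\big)\to-\kappa a^{3/2}.$$

The remaining facts are deterministic. Our normalization is $I(e)=\frac12I_{\rm DDV}(2e)$.

**(D1)** [DDV, Theorem 1.1 and §1.1] Each $e_\mu$ is continuous and determines $\mu$. The sublevel sets of $I$ are compact. If $e\le e'$ are distinct and have finite rate, then $I(e)<I(e')$. By definition, $e_\mu\ge d$, and $e_\mu$ satisfies the reverse triangle inequality
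$$e(s,x;t,y)\ge e(s,x;r,z)+e(r,z;t,y).$$

**(D2)** [DDV, Proposition 2.1] Under finitely many constraints $e(u_i)\ge a_i$, the minimum of $I$ is attained at some $e_\nu$ with the following structure. The suprema defining $e_\nu(u_i)$ are attained by paths $\pi_i$. The union of their graphs consists of finitely many line segments. The measure $\nu$ is carried by these segments and has constant density on each.

**(D3)** [DDV, Example 2.2, after a shear] For $u=(0,x;1,y)$ and $\rho\ge0$, the minimum of $I$ subject to $(e-d)(u)\ge\rho$ is $\kappa\rho^{3/2}$. The unique minimizing measure has constant density $\rho$ on the segment joining the endpoints of $u$.

**(D4)** [DT2, Theorem 1.1] In the setting of Theorem 3, $\phi_*$ exists and is unique, and
$$\min\{I(e):e(0,0;1,\cdot)|_\Lambda=\psi\}=\mathcal E.$$
Every minimizer satisfies $e(0,0;\cdot,\cdot)=H$ on $(0,1]\times\mathbb R$.

## 3. Estimates uniform in the time scale

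For a sequence of events, write
$$\operatorname{rate}(B_n)=-\limsup_n S^{-1}\log P(B_n).$$
We repeatedly use $T\le A\le S$ and $N=o(S)$.

For $u\in U$, its *$\ell$-tube* is the open set of $(r,z)$ with $s<r<t$ that lie within horizontal distance $\ell$ of the segment joining the endpoints of $u$. Let $W^\ell(u)$ be the conditional expectation of $W(u)$ given the noise in this tube, in scaled coordinates.

Put $D=[0,1]\times[-1,1]\times[3,7]\times[-1,1]$ and $V_\tau(s,x;t,y)=W^\circ(\tau s,\sqrt\tau x;\tau t,\sqrt\tau y)$. Let $\|V_\tau\|_*$ be the sum of the supremum norm and the Hölder-$\frac1{16}$ seminorm of $V_\tau$ on $D$.

**Lemma 1.** *There is a universal $C$ such that*
$$\|W^\circ(u)\|_p\le Ce^{Cp^2|u|}\qquad(p\ge2), \tag{4}$$
$$\|W(u)-W^\ell(u)\|_p\le Ce^{Cp^2T|u|-2A\ell^2/|u|}\qquad(p\ge2), \tag{5}$$
$$\big\|\,\|V_\tau\|_*\big\|_p\le Ce^{Cp^2\tau}\qquad(p\ge32). \tag{6}$$

*Proof.* Expand a value of $W^\circ$ of duration $\tau$ in chaoses as $\sum_k\Xi_k$. The kernel of $\Xi_k$ is the $k$-point density of a Brownian bridge. Since $q_t^2=(4\pi t)^{-1/2}q_{t/2}$, its square is a function of the times multiplied by the $k$-point density of a bridge with diffusivity $\frac12$. Integrating gives
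$$E\,\Xi_k^2=\frac{\sqrt\pi\,(\tau/4)^{k/2}}{\Gamma((k+1)/2)}.$$
Hypercontractivity gives $\|\Xi_k\|_p\le p^{k/2}\|\Xi_k\|_2$. Hence
$$\sum_k\|\Xi_k\|_p\le\sum_k\Big(\frac{(Cp^2\tau)^k}{k!}\Big)^{1/4}\le C'e^{C'p^2\tau},$$
which is (4).

Conditioning on the tube restricts each kernel to points in the tube. In unscaled coordinates the duration is $T|u|$ and the half-width is $NT\ell$. The bridge with diffusivity $\frac12$ leaves this tube with probability at most $2e^{-4A\ell^2/|u|}$. So the $k$-th chaos of $W-W^\ell$ has second moment at most $2e^{-4A\ell^2/|u|}E\,\Xi_k^2$. Summing as before gives (5).

For (6), note that $V_\tau(u)q_{|u|}(y-x)$ solves the mild equation with noise $\tau^{1/4}\xi$. Let $u,u'\in D$ have the same starting point $(s,x)$. By the Burkholder–Davis–Gundy inequality, with constant $2\sqrt p$, and by (4), the increment of the stochastic integral has $L^p$ norm at most
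$$C(p^2\tau)^{1/4}e^{Cp^2\tau}\Big(\int_s^7\!\!\int\big[q_{t-r}(y-z)-q_{t'-r}(y'-z)\big]^2q_{r-s}(z-x)^2\,dz\,dr\Big)^{1/2}.$$
For $r<s+1$, the bracket is $O(\|u-u'\|)$ and $q_{r-s}^2$ is integrable. For $r\ge s+1$ we have $q_{r-s}\le1$, and the standard heat-kernel estimate bounds the integral by $C(|t-t'|^{1/2}+|y-y'|)$.

The heat kernel is smooth and bounded below on $D$. Therefore
$$\|V_\tau(u)-V_\tau(u')\|_p\le Ce^{Cp^2\tau}\|u-u'\|^{1/4}.$$
Time reversal extends this to all $u,u'\in D$. The dyadic grid of level $j$ in $D$ has $O(2^{4j})$ edges. For $p\ge32$, the largest increment along these edges thus has $L^p$ norm at most $Ce^{Cp^2\tau}2^{-j/8}$. Chaining gives (6). ∎

**Lemma 2.** *For $u\in U$ and $a>0$,*
$$S^{-1}\log P(X(u)\ge a)\to-\kappa a^{3/2}|u|^{-1/2}. \tag{7}$$
*For $\delta,R>0$,*
$$\sup_{|u|\le R}S^{-1}\log P(X(u)\le-\delta)\to-\infty. \tag{8}$$

*Proof.* For (7), use invariance and replace $T$ by $T|u|$ to reduce to $u=(0,0;1,0)$. Pass to a subsequence along which $N$ converges in $[1,\infty]$.

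If the limit is finite, then $T\to\infty$ and the first part of (T2) applies. If it is infinite, the second part of (T2) gives the lower bound. By compactness it also gives the upper bound for $X(u)\in[a,M]$. Finally, (4) with $p=2N$ gives $P(X(u)>M)\le e^{-S(2M-C)}$, and we take $M$ large.

For (8), apply (T1) with
$$b^2\ge c\min\{A^2T^{-1/2},A^2T^{-2/3}\}=cS\min\{A^{1/2},S^{1/3}\},$$
where $c$ depends on $\delta$ and $R$. ∎

**Lemma 3.** *Let $R,\eta,b,\delta,M>0$.*

*(a) For compact $Q\subset U$, the event $\{\inf_QX\le-\delta\}$ has infinite rate.*

*(b) There are universal $c_0,C_0>0$ such that, for $a\ge C_0\eta$, the event*
$$\{X(u)>a+b(|x|+|y|)\text{ for some }u\text{ with }|s|,|t|\le R,\ \eta\le|u|\le2\eta\}$$
*has rate at least $c_0a^{3/2}\eta^{-1/2}$.*

*(c) For $a$ large enough, outside an event of rate at least $M$, we have $X(u)\le a+|x|+|y|$ for all $u$ with $|s|,|t|\le R$ and $|u|\ge\eta$.*

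*Proof.* Given $s_0\in\mathbb R$ and an affine function $\chi$, define a *cell* by
$$s-s_0\in[0,\tfrac\eta3],\qquad t-s_0\in[\eta,\tfrac{7\eta}3],\qquad|x-\chi(s)|,\ |y-\chi(t)|\le\sqrt{\eta/(3A)}.$$
By translation and shear invariance, $W$ on a cell is a copy of $V=V_{T\eta/3}$ on $D$, after an affine change of variables.

Discretize the slope and intercept of $\chi$ at a mesh of order $A^{-1/2}$. This shows that $C(R,\eta)A(j+1)^2$ cells cover
$$\{u:\ |s|,|t|\le R,\ \eta\le|u|\le2\eta,\ j\le|x|+|y|\le j+1\}.$$
On each cell, $T|u|/24\le A\eta$. For $m\ge32$, (6) with $p=mN$ gives
$$P(\|V\|_*\ge e^{A\theta})\le C^{mN}e^{-Sm(\theta-Cm^2\eta)}. \tag{9}$$

For (b), choose $m=c\sqrt{a/\eta}$ with $c$ so small that $Cm^2\eta\le a/4$. If $C_0$ is large, then $m\ge32$ and $\eta\le a/4$. Apply (9) with $\theta=a+bj-\eta$ and sum over cells. The probability is at most
$$C(R,\eta)\,A\,C^{mN}e^{-Sma/2}\sum_{j\ge0}(j+1)^2e^{-Smbj}.$$
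This proves (b). Part (c) follows by applying (b) to finitely many ranges of $|u|$.

For (a), we may assume $\eta\le|u|\le2\eta$ on $Q$. Fix a large $\theta$, and cover $Q$ by $O(A)$ cells. By (9) with $m=32$, we have $\|V\|_*\le e^{A\theta}$ on all these cells, outside an event of rate at least $32(\theta-C\eta)$.

In each cell, take the image of a net in $D$ of mesh $e^{-16(\theta+\delta+\eta)A}$. There are $e^{O(A)}\le e^{O(S)}$ net points in total. By (8), $X>-\delta/2$ at all of them outside an event of infinite rate.

Outside both events, any $u$ and its nearest net point $u'$ satisfy
$$W(u')\ge e^{-(\delta/2+\eta)A},\qquad|W(u)-W(u')|\le e^{-(\delta+\eta)A}.$$
So $W(u)\ge W(u')/2$, and $X(u)>-\delta$ for large $n$. Now let $\theta\to\infty$. ∎

**Lemma 4 (decoupling).** *Let $u_1,\dots,u_k$ have disjoint $\ell$-tubes and satisfy $|u_i|\le\eta\le1$. Let $a_i>0$ and $\beta=\kappa\sum_ia_i^{3/2}|u_i|^{-1/2}$. Then, with $C_1$ universal,*
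$$P(X(u_i)\ge a_i\text{ for all }i)=e^{-S(\beta+o(1))}+O\big(e^{-S(4\ell^2/\eta-C_1)}\big).$$

*Proof.* By (5) with $p=2N$, for large $n$,
$$\epsilon_n:=\sum_iP\big(|W(u_i)-W^\ell(u_i)|>e^{-A}\big)\le ke^{-S(4\ell^2/\eta-C_1)}.$$
The condition $X(u_i)\ge a_i$ means $W(u_i)\ge w_i$, where $w_i=e^{Aa_i-T|u_i|/24}\ge e^{-A/24}$. The variables $W^\ell(u_i)$ are independent. Replace $W$ by $W^\ell$, factorize, and replace back. For large $n$ this gives
$$\prod_iP(W(u_i)\ge3w_i)-2\epsilon_n\le P(X(u_i)\ge a_i\ \forall i)\le\prod_iP(W(u_i)\ge w_i/4)+2\epsilon_n.$$
By (7) and the continuity of its limit in $a$, both products equal $e^{-S(\beta+o(1))}$. ∎

Set $K(u)=(A/2\pi|u|)^{1/2}e^{AL_n(u)}$. The Chapman–Kolmogorov identity becomes
$$K(u)=\int K(s,x;r,z)K(r,z;t,y)\,dz. \tag{10}$$

**Lemma 5.** *Given a compact $Q\subset U$ and $\eta,M>0$, there is an $R$ such that, outside an event of rate at least $M$,*
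$$K(u)\le2\int_{-R}^RK(s,x;r,z)K(r,z;t,y)\,dz \tag{11}$$
*for all $u\in Q$ and $r\in[s+\eta,t-\eta]$. Moreover, $(L_n)$ is exponentially tight in $C(U)$.*

*Proof.* Apply Lemma 3(a) and (c). Outside an event of rate at least $M$, we have $K\ge e^{-CA}$ on $Q$, and the integrand in (10) is at most $e^{A(C-z^2/C)}$. Here $C=C(Q,\eta,M)$. This gives (11) for large $R$.

Next fix $\delta,M>0$. Choose $\eta$ so small that
$$3\eta\le\min_Q|u|,\qquad C_0\eta\le\delta,\qquad c_0\delta^{3/2}\eta^{-1/2}\ge M,$$
and take $R$ as in (11). Let $u=(s,x;t,y)$ and $u'=(s,x;t',y')$ lie in $Q$, with $\|u-u'\|\le\theta\le\eta/2$. Put $r=t-3\eta/2$.

Apply Lemma 3(a), and Lemma 3(b) with $a=\delta$ and $b$ small. Outside an event of rate at least $M$, we have $|X|\le2\delta$ at $(r,z;t,y)$ and $(r,z;t',y')$, for all such $u,u'$ and all $|z|\le R$.

For small $\theta$, the values of $d$ at these two points differ by at most $\delta$. So (10) and (11) bound both $K(u)/K(u')$ and its inverse by $4e^{5\delta A}$. Thus $|L_n(u)-L_n(u')|\le6\delta$ for large $n$.

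The starting point is handled in the same way. Writing $\omega_Q$ for the modulus of continuity on $Q$, we obtain
$$\lim_{\theta\to0}\operatorname{rate}\big(\omega_Q(L_n,\theta)>\delta\big)=\infty$$
for every compact $Q$ and every $\delta>0$. By Lemma 3, also $\operatorname{rate}(\sup_Q|L_n|>b)\to\infty$ as $b\to\infty$.

Exhaust $U$ by compact sets $Q_j$. Choose $b_j$ and $\theta_j$ so that
$$P\Big(\sup_{Q_j}|L_n|>b_j\ \text{ or }\ \omega_{Q_j}(L_n,\theta_j)>1/j\Big)\le e^{-(M+j)S}$$
for all large $n$. Each $L_n$ is continuous, so after adjusting $b_j$ and $\theta_j$ this holds for all $n$. Summing over $j$ and using the Arzelà–Ascoli theorem proves exponential tightness. ∎

## 4. Theorem 1: the upper bound

Put $J(e)=\sup_O\operatorname{rate}(L_n\in O)$, where $O$ ranges over neighborhoods of $e$. Exponential tightness and finite covers give $\operatorname{rate}(L_n\in F)\ge\inf_FJ$ for every closed $F$. It therefore suffices to fix $e$ with $J(e)<\infty$ and prove $I(e)\le J(e)$.

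**Step 1: basic properties of $e$.** Lemma 3(a) gives $e\ge d$. We claim that, for $s<r<t$,
$$e(u)=\max_z\{e(s,x;r,z)+e(r,z;t,y)\}. \tag{12}$$
Apply Lemma 5 with $M>J(e)$. For every neighborhood $O$ of $e$, the event that $L_n\in O$ and (11) holds has positive probability for infinitely many $n$. So there are realizations of $L_{n_j}$, with $n_j\to\infty$, that converge to $e$ and satisfy (10) and (11). Laplace's method gives (12) with the maximum taken over $[-R',R']$, for every $R'\ge R$. This proves the claim.

Put $\Theta(u)=\kappa\,(e-d)(u)^{3/2}|u|^{-1/2}$. Then
$$\sum_{i=1}^k\Theta(u_i)\le J(e) \tag{13}$$
in each of the following cases:

1. The time intervals of the $u_i$ do not overlap.
2. Their $\ell$-tubes are disjoint, $|u_i|\le\eta\le1$, and $4\ell^2/\eta-C_1>J(e)$.

To see this, discard the terms that vanish, and take $0<a_i<(e-d)(u_i)$. The set $\{e':(e'-d)(u_i)\ge a_i\ \forall i\}$ is a neighborhood of $e$. Bound its probability using independence and (7) in the first case, and Lemma 4 in the second. Then let $a_i\uparrow(e-d)(u_i)$.

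In the first case, Hölder's inequality also gives
$$\sum_i(e-d)(u_i)\le C_e\Big(\sum_i|u_i|\Big)^{1/3},\qquad C_e=(J(e)/\kappa)^{2/3}. \tag{14}$$

**Step 2: geodesics.** Write $\gamma[a,b]=(a,\gamma(a);b,\gamma(b))$. Fix $u$. Repeated bisection using (12) defines $\gamma$ at the dyadic points of $[s,t]$, so that the values $e(\gamma[a,b])$ sum to $e(u)$ over every dyadic partition.

By (14), over each such partition,
$$\sum\frac{(\gamma(b)-\gamma(a))^2}{2(b-a)}\le C_e|u|^{1/3}-e(u).$$
Hence $\gamma$ extends to an $H^1$ path.

Put $w(r)=e(\gamma[s,r])$ and $w(s)=0$. The reverse triangle inequality contained in (12) gives
$$w(b)-w(a)=e(\gamma[a,b])$$
for dyadic $a<b$. By continuity, this holds for all $s\le a<b\le t$. By (14) and the bound $|d(\gamma[a,b])|\le\frac12\int_a^b\dot\gamma^2$, the function $w$ is absolutely continuous.

For almost every $r$, as $[a,b]\ni r$ shrinks to $r$, we therefore have
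$$\frac{(e-d)(\gamma[a,b])}{b-a}\longrightarrow\rho(r):=\dot w(r)+\tfrac12\dot\gamma(r)^2\ge0. \tag{15}$$

**Step 3: the network measure.** Take a dense sequence $(u_i)$ in $U$, with associated $\gamma_i,w_i,\rho_i$. Let $G_i\subset(s_i,t_i)$ be the open set of times at which $\gamma_i$ meets no $\gamma_j$ with $j<i$.

Choose compact sets $F_i\subset G_i$ for $i\le k$. The graphs of $\gamma_i|_{F_i}$ are disjoint compact sets. So their mutual distances exceed $4\ell$ for some $\ell>0$.

For each $i$, consider the chords $\gamma_i[a,b]$ over the intervals $[a,b]=[j\eta,(j+1)\eta]$ that meet $F_i$. For small $\eta$, their $\ell$-tubes lie within distance $2\ell$ of the graph of $\gamma_i|_{F_i}$. All these tubes are then disjoint, and (13) applies.

Let $\eta\to0$, using (15) and Fatou's lemma. Then let $F_i\uparrow G_i$ and $k\to\infty$. We obtain
$$\kappa\sum_i\int_{G_i}\rho_i^{3/2}\le J(e).$$
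So the densities $\rho_i\mathbf 1_{G_i}$ define a network measure $\mu$ with $I(e_\mu)\le J(e)$.

**Step 4: $e=e_\mu$.** Let $\gamma$ be any $H^1$ path joining the endpoints of $u$. Put
$$\varphi(r)=e(\gamma[s,r])+\tfrac12\int_s^r\dot\gamma^2,\qquad\varphi(s)=0.$$
By (12) and $e\ge d$,
$$\varphi(b)-\varphi(a)\ge e(\gamma[a,b])+\tfrac12\int_a^b\dot\gamma^2\ge0.$$
If $a$ and $b$ both lie in $\{\gamma=\gamma_i\}$, then $e(\gamma[a,b])=w_i(b)-w_i(a)$. Almost every point of this set is non-isolated, and $\dot\gamma=\dot\gamma_i$ almost everywhere on it. Differentiating along the set gives
$$\dot\varphi\ge\rho_i\quad\text{a.e. on }\{\gamma=\gamma_i\}. \tag{16}$$
The sets $G_i\cap\{\gamma=\gamma_i\}$ are disjoint, and $\varphi$ is nondecreasing. So
$$\varphi(t)\ge\int_s^t\dot\varphi\ge\mu(\operatorname{graph}\gamma).$$
This proves $e\ge e_\mu$.

For $\gamma=\gamma_j$ we have $\dot\varphi=\rho_j$. By (16) and symmetry, $\rho_i=\rho_j$ almost everywhere on $\{\gamma_i=\gamma_j\}$. The sets $G_i\cap\{\gamma_i=\gamma_j\}$ with $i\le j$ cover $[s_j,t_j]$ up to finitely many points. Hence $\mu(\operatorname{graph}\gamma_j)=\int\rho_j$, and
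$$e_\mu(u_j)\ge\int\big(\rho_j-\tfrac12\dot\gamma_j^2\big)=w_j(t_j)=e(u_j).$$
Both $e$ and $e_\mu$ are continuous, so they are equal. Thus $I(e)\le J(e)$. ∎

## 5. Theorem 1: the lower bound

Let $I(e)<\infty$, and let $O$ be an open neighborhood of $e$. With $(u_i)$ dense in $U$, put
$$\mathcal C_k=\{e':e'(u_i)\ge e(u_i)-1/k\text{ for all }i\le k\}.$$
For some $k$,
$$\inf_{\mathcal C_k\setminus O}I>I(e). \tag{17}$$
Otherwise, compactness of the sublevel sets would give an $e'\notin O$ with $e'\ge e$ and $I(e')\le I(e)$. This contradicts (D1). Fix a $k$ for which (17) holds.

Apply (D2) with $a_i=e(u_i)$ for $i\le k$. Subdivide the segments so that they meet only at endpoints and each $\pi_i$ is a concatenation of them. Identify each segment with its pair of endpoints $v_j\in U$, and let $\rho_j$ be its density. Then
$$\kappa\sum_j\rho_j^{3/2}|v_j|\le I(e),\qquad\sum_{v_j\subset\pi_i}\big(d(v_j)+\rho_j|v_j|\big)\ge e(u_i). \tag{18}$$

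Shorten every segment at both ends, removing total $\nu$-mass at most $1/k$. The shortened segments are disjoint and compact, so their $\ell$-tubes are disjoint for some $\ell>0$. Cut those of positive density into pieces of duration at most $\eta\le1$, where $4\ell^2/\eta-C_1>I(e)$.

Let $F$ be the closed set of $e'$ such that $(e'-d)(v)\ge\rho_j|v|$ for every $j$ and every piece $v$ of $v_j$. Lemma 4 and (18) give
$$P(L_n\in F)\ge e^{-S(I(e)+o(1))}.$$

Any $e'\in F$ of finite rate satisfies $e'\ge d$ and the reverse triangle inequality. Since $d$ is additive along a segment, (18) gives $e'\in\mathcal C_k$. By (17) and the upper bound already proved,
$$\operatorname{rate}(L_n\in F\setminus O)>I(e).$$
Subtracting gives $P(L_n\in O)\ge e^{-S(I(e)+o(1))}$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

We use a standard variant of the contraction principle.

**Lemma 6.** *Let $Y_n$ satisfy an LDP with speed $S$ and good rate function $\mathcal I$ in a metric space. Let $\Phi_n$ be measurable maps into another metric space. Suppose that, for every $M$, there is a closed set $G$ with $\operatorname{rate}(Y_n\notin G)\ge M$ such that $\Phi_{n_j}(y_j)\to\Phi(y)$ whenever $n_j\to\infty$ and $y_j\to y$ in $G$. Then $\Phi_n(Y_n)$ satisfies the LDP with good rate function $h\mapsto\inf_{\Phi^{-1}(h)}\mathcal I$.*

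*Proof.* The LDP lower bound gives $\{\mathcal I<M\}\subset G$. A diagonal argument shows that $\Phi$ is continuous on $G$. So the new rate function is good.

Suppose $\mathcal I(y)<M$ and $\Phi(y)$ lies in an open set $O$. Then some neighborhood $O'$ of $y$ satisfies $\Phi_n(O'\cap G)\subset O$ for all large $n$. This gives the lower bound.

For closed $F$, let $F_k$ be the closure of $\bigcup_{n\ge k}(G\cap\Phi_n^{-1}F)$. These sets decrease to a subset of $\Phi^{-1}F$. By goodness, $\lim_k\inf_{F_k}\mathcal I\ge\inf_{\Phi^{-1}F}\mathcal I$. Apply the upper bound to $F_k$, and let $k\to\infty$ and then $M\to\infty$. ∎

**Deterministic data.** Take $Y_n=L_n$, define $\Phi_n$ by (2), and put $\Phi(e)=f\star e$. Let
$$G=\{e:(e-d)(0,x;t,y)\le a+|x|+|y|\text{ for all }x\in\mathbb R,\ (t,y)\in Q\}.$$
By Lemma 3(c), $\operatorname{rate}(L_n\notin G)\ge M$ for large $a$.

Suppose that, along a subsequence, $e_n\to e$ in $G$ and $(t_n,y_n)\to(t,y)$ in $Q$. The functions $g_n=e_n(0,\cdot\,;t_n,y_n)$ converge locally uniformly to $g=e(0,\cdot\,;t,y)$. All of them are at most $C-x^2/C$.

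The contribution of $|x|>R$ to either $\int e^{Ag_n}dm_n$ or $\int e^{Ag}dm_n$ is at most
$$e^{A(C-R^2/(2C))}\int e^{-Ax^2/(2C)}\,dm_n\le e^{A(C'-R^2/(2C))}.$$
For large $R$, this is exponentially smaller than $e^{A\sup(f+g)}$. On $[-R,R]$, $g_n\to g$ uniformly. Hence
$$A^{-1}\log\int e^{Ag_n}dm_n\to\sup(f+g).$$
The sequence $(t_n,y_n)$ was arbitrary, so $\Phi_n(e_n)\to f\star e$ uniformly on $Q$. Lemma 6 applies.

**Brownian data.** Here $m_n=\sqrt A\,e^{Af_n}dx$, where $f_n=\sigma B(NT\,\cdot)/A$ has the law of $\sigma S^{-1/2}B$. By Schilder's theorem and independence [DZ], $(L_n,f_n)$ satisfies the LDP with good rate function $I(e)+\int f'^2/(2\sigma^2)$, subject to $f(0)=0$.

Add the condition $|f(x)|\le a(1+|x|)$ to the definition of $G$. This condition fails with probability at most $4e^{-2a^2S/\sigma^2}$. Now absorb $f_n$ into $g_n$, and repeat the preceding argument with the flat data $\sqrt A\,dx$. ∎

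## 7. Limit shapes

Enlarge $Q$ so that it contains the conditioning points, and let $\Pi$ denote restriction to those points. Let $\mathcal J$ be the rate function in Theorem 2. For a closed set $F$, suppose that
$$m=\min\{\mathcal J(h):\Pi h\in F\}<\infty,$$
and let $\mathcal H$ be the set of minimizers.

By goodness, for every $\zeta>0$ there are $\delta_0,\theta>0$ such that $\mathcal J\ge m+\theta$ on the closed set
$$\{h:\operatorname{dist}(\Pi h,F)\le\delta_0,\ \operatorname{dist}(h,\mathcal H)\ge\zeta\}.$$
Suppose that $E_n\subset\{\operatorname{dist}(\Pi h_n,F)\le\delta_0\}$ and $P(E_n)\ge e^{-S(m+o(1))}$. Then
$$\limsup_n S^{-1}\log P\big(\operatorname{dist}(h_n,\mathcal H)\ge\zeta\mid E_n\big)\le-\theta.$$

For the window events, take $F$ to be a single point. The LDP gives the required lower bound on $P(E_n)$. Goodness gives the matching upper bound as $\delta\to0$.

For the tail events, take $F=[\alpha,\infty)$. The LDP gives $S^{-1}\log P(E_n)\to-m$, provided $m$ is continuous in $\alpha$. The formulas below show this continuity. They also show that all minimizers have $h(1,0)=\alpha$, so both kinds of event have the same minimizers.

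If the data are even in law and $\mathcal H$ consists of two distinct mirror images, reflection invariance makes them equally likely. It remains to solve the variational problems.

**Proof of Theorem 3.** For the narrow wedge, $f\star e=e(0,0;\cdot,\cdot)$. The minimum and the minimizing shape are given by (D4). ∎

**Proof of Theorem 4.** Suppose $I(e)<\infty$ and $(f\star e)(1,0)\ge\alpha$. By (D3), $(e-d)(0,\cdot\,;1,0)$ is bounded. So the supremum defining $(f\star e)(1,0)$ is attained at some $z$, and
$$(e-d)(0,z;1,0)\ge\alpha-f(z)+z^2/2\ge\alpha-\alpha_0.$$
By (D3), $I(e)\ge\kappa(\alpha-\alpha_0)^{3/2}$. Equality holds exactly when $z\in\mathcal Z$ and $e=e_\mu$, where $\mu$ has density $v^2/2$ on the segment $\chi(r)=(1-r)z$, $0\le r\le1$.

We now compute $(f\star e_\mu)(t,y)$ for $t\le1$. It is at least $h^0(t,y)$, and paths that avoid $\chi$ contribute at most $h^0(t,y)$.

Consider a path that first meets $\chi$ at time $a$ and last meets it at time $b$. The reverse triangle inequality for $d$ gives
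$$h^0(a,\chi(a))\le\alpha_0+(1-a)z^2/2=f(z)-az^2/2,$$
where $h^0(0,\cdot)=f$. So it is at least as good to start at $z$, follow $\chi$ until time $b$, and then go straight to $(t,y)$. With $Y=y-\chi(t)$, this route has value
$$f(z)-\frac{(y-z)^2}{2t}+\frac{Y^2}{2t}+\frac{v^2b}2-\frac{Y^2}{2(t-b)}.$$
The maximum is attained at $t-b=\min(t,|Y|/v)$, which gives (3).

Finally, $H_z-h^0=v^2t/2$ at $y=(1-t)z$, and $H_z-h^0<v^2t/2$ at every other $y$. So distinct $z$ give distinct shapes. ∎

**Proof of Theorem 5.** Let $(e,f)$ have finite cost and satisfy $(f\star e)(1,0)\ge\alpha$. The supremum is attained at some $x$. With $\rho=(e-d)(0,x;1,0)$, we have $f(x)+\rho\ge\alpha+x^2/2$.

By (D3) and convexity,
$$I(e)\ge\kappa\rho^{3/2}\ge2v\rho-\frac{v^3}3.$$
Completing the square gives
$$\frac1{2\sigma^2}\int f'^2\ge2vf(x)-2\sigma^2v^2|x|.$$
Add these inequalities and use $v^2(1+3\sigma^4)=2\alpha$. The result is
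$$I(e)+\frac1{2\sigma^2}\int f'^2\ge\frac43v\alpha+v(|x|-z)^2.$$

The cost equals $\frac43v\alpha=\kappa\alpha^{3/2}/\sqrt{1+3\sigma^4}$ exactly when all of the following hold:

* $x=\pm z$;
* $f'=\pm2z$ between $0$ and $x$, and $f'=0$ elsewhere;
* $e=e_\mu$, where $\mu$ has density $v^2/2$ on the segment from $(0,x)$ to $(1,0)$.

Both choices of sign satisfy the constraint, since $2z^2-z^2/2+v^2/2=\alpha$.

For the plus sign, $f(x)=2z\min(x_+,z)$, and $z$ is the unique maximizer of $f(x)-x^2/2$. The computation in the proof of Theorem 4 then gives $f\star e=H_+$. The minus sign gives $H_-$.

Lastly, $H_+(t,z)\ge2z^2$ for all $t\in(0,1]$, whereas $H_+(t,-z)\to0$ as $t\downarrow0$. Hence $H_+\ne H_-$. ∎
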